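# Almost-Optimal Exact Distance Oracles for Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that every real-weighted digraph excluding a fixed minor has an exact distance oracle with $O(n^{1+\varepsilon})$ space and $O(\log n)$ query time, for every fixed $\varepsilon>0$. The best previous space bound for $K_h$-minor-free graphs at this query time was $O(n^{2-1/(4h-1)})$. We also obtain $n^{1+o(1)}$ space with $\log^{1+o(1)}n$ query time, which improves the best known tradeoff even for planar graphs. For undirected weighted minor-free graphs, we obtain constant query time with $O(n^{3/2+\varepsilon})$ space.

## 1. Introduction

An exact distance oracle stores a graph so that the distance $d(u,v)$ between any two vertices can be reported quickly.

### Previous results

For weighted planar digraphs the problem is nearly resolved. Building on Voronoi-diagram methods [3, 15, 5], Long and Pettie [20] obtained $n^{1+o(1)}$ space with $\log^{2+o(1)}n$ query time, or $n\log^{2+o(1)}n$ space with $n^{o(1)}$ query time. The journal version [4] also gives $n^{4/3+o(1)}$ space with $\log^{1+o(1)}n$ query time. Mozes and Prigan [22] construct the first two oracles in $n^{1+o(1)}$ time.

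For $K_h$-minor-free graphs, the known space bounds with polylogarithmic query time are close to quadratic.

- Le and Wulff-Nilsen [19] obtained space $n^{2-\Theta(1/h)}$ for unweighted graphs. Their query time is $O(1)$ for undirected graphs and $O(\log n)$ for digraphs.
- Karczmarz and Zheng [18] obtained space $O(n^{2-1/(4h-1)})$ and query time $O(\log n)$ for real-weighted digraphs. They remark that the planar techniques, including Voronoi diagrams, "seem completely hopeless" beyond bounded genus.

Constant query time with truly subquadratic space is also known for unweighted undirected planar graphs: [14] gives space $O(n^{5/3+\varepsilon})$, and [13] sharpens the underlying pattern bound. I know of no such result for arbitrary real weights, even in planar graphs.

### New results

A digraph is $K_h$-minor-free if its underlying undirected graph is. Space is measured in words. A word holds $O(\log n)$ bits or one real number, and reals are only added, subtracted and compared. Hidden constants depend on $h$ and, where present, on $\varepsilon$.

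**Theorem 1.** Let $G$ be an $n$-vertex $K_h$-minor-free digraph with real arc lengths and no negative cycle. For every integer $1\le m\le\log n$, there is an exact distance oracle for $G$ with space $O(m^2n^{1+1/m})$ and query time $2^{O(m)}\log n$. In particular:

| Space | Query time | Choice of $m$ |
|---|---|---|
| $O(n^{1+\varepsilon})$ | $O(\log n)$ | $\lceil1/\varepsilon\rceil$ |
| $n^{1+o(1)}$ | $\log^{1+o(1)}n$ | $\lceil\sqrt{\log\log n}\rceil$ |
| $n\log^{2+o(1)}n$ | $n^{o(1)}$ | $\lceil\log n/\sqrt{\log\log n}\rceil$ |

**Theorem 2.** Every $n$-vertex undirected $K_h$-minor-free graph with nonnegative real edge lengths has an exact distance oracle with space $O(n^{3/2+\varepsilon})$ and query time $O(1)$, for every fixed $\varepsilon>0$.

Both oracles are deterministic and can be built in polynomial time. We do not claim the almost-linear construction time known for planar graphs.

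### Approach

As in [5], a query advances along the shortest path through the boundaries of larger and larger regions. The key idea comes from Long and Pettie [20]. One need not identify the next boundary vertex exactly. It suffices to narrow it down to $O(1)$ candidates by non-recursive tests of which side of a curve the target lies on, and then to try every candidate. We also use their device of describing a shortest path inside a region by its first and last boundary vertices.

Three further ingredients carry this idea beyond the plane.

1. **Side tests by parity (Section 4).** Iterating the first/last-vertex description evaluates a side test with $O(m)$ table lookups, on any surface of bounded genus.
2. **Few candidates along a vortex (Section 5).** Voronoi cells can alternate arbitrarily often along a vortex. Nevertheless, if there are $K$ cells, the vortex splits into $O(K)$ intervals that each meet $O(1)$ cells.
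3. **A two-sided query (Section 6).** Advancing from both endpoints removes the need for a multiple-source shortest-path structure.

## 2. Reduction to a surface with vortices

A graph is *$k$-nearly embedded* if it equals $G_0\cup W_1\cup\dots\cup W_p$, with $p\le k$, where:

- $G_0$ is embedded in a closed connected surface of Euler genus at most $k$.
- The *vortices* $W_i$ are pairwise vertex-disjoint.
- There are disjoint closed discs $\Delta_i$ such that $\Delta_i$ meets $G_0$ exactly in the vertices of $V(G_0)\cap V(W_i)$, all of which lie on its boundary.
- If these vertices are $x_1,\dots,x_t$ in cyclic order, then $W_i$ has a path decomposition $Y_1,\dots,Y_t$ with $x_j\in Y_j$ and $|Y_j|\le k$.

We use four published facts.

**(F1) Structure theorem** [23], algorithmic in [7]. For each $h$ there is a $k$ such that every $K_h$-minor-free graph has a tree decomposition with two properties. Adjacent bags share at most $k$ vertices, and every torso becomes $k$-nearly embedded after deleting at most $k$ *apex* vertices. The decomposition and embeddings are computable in polynomial time. (The torso of a bag is the subgraph it induces, with each intersection with an adjacent bag made into a clique.)

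**(F2) Converse** [17]. A $k$-nearly embedded graph with at most $k$ added apex vertices excludes a clique minor whose size depends only on $k$.

**(F3) Sparsity** [21]. A simple $K_h$-minor-free graph on $r$ vertices has $O(r)$ edges.

**(F4) Separators** [1]. A $K_h$-minor-free graph on $r$ vertices with nonnegative vertex weights has a set of $O(\sqrt r)$ vertices whose removal leaves components of at most $2/3$ of the total weight each. This set is computable in polynomial time.

By reweighting with vertex potentials, we assume that all lengths are nonnegative.

**Lemma 3.** It suffices to prove the bounds of Theorems 1 and 2 for $O(1)$-nearly embedded graphs, for all $m\ge1$.

*Proof.* Take the decomposition from (F1), with bags $V_t$. We may assume that no bag is contained in an adjacent one, so $\sum_t|V_t|=O(n)$.

Give each torso edge $xy$ the lengths $d_G(x,y)$ and $d_G(y,x)$, omitting infinite arcs. Distances in the torso then equal distances in $G$. Build an oracle for the torso minus its apices, and store all distances between the apices and $V_t$. We can now find $d_G(x,y)$ for $x,y\in V_t$ with one oracle query and $O(1)$ further work.

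Assign each vertex $v$ a *home* node whose bag contains it, and take a centroid decomposition of the decomposition tree. For each of the $O(\log n)$ centroid ancestors $t$ of the home, define a set $A(v,t)$ as follows. If $t$ is the home, then $A(v,t)=\{v\}$. Otherwise $A(v,t)=V_t\cap V_{t'}$, where $t'$ is the neighbour of $t$ towards the home. Store the distances in both directions between $v$ and $A(v,t)$.

Given $u,v$, find the lowest common centroid ancestor $t$ of their homes in $O(1)$ time [16]. It lies on the tree path between the homes, so every $u$–$v$ path meets $V_t$. The first vertex of such a path in $V_t$ lies in $A(u,t)$, and the last lies in $A(v,t)$. Hence
$$d_G(u,v)=\min_{x\in A(u,t),\ y\in A(v,t)}\bigl(d_G(u,x)+d_G(x,y)+d_G(y,v)\bigr).$$
This takes $O(1)$ oracle queries. The additional space is $O(n\log n)$, which is $O(mn^{1+1/m})$. ∎

**Lemma 4 (normal form).** Distance queries in an $n$-vertex $O(1)$-nearly embedded digraph reduce to distance queries in a graph $H$ of size $O(n)$ with the following properties.

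1. $H$ is simple and connected and has minimum degree at least 2. Every edge has a finite nonnegative length in each direction.
2. $H$ contains a subgraph $P$ that is a simplicial triangulation of a closed connected surface of Euler genus $g=O(1)$.
3. $P$ contains $p=O(1)$ vertex-disjoint paths, called *rims*. If a vertex of $P$ is on no rim, all its incident edges belong to $P$.
4. Each rim vertex $x$ has a *bag* $Y(x)\ni x$ of $O(1)$ vertices. Every vertex outside $P$ lies in some bag.
5. Let $H^+$ be obtained from $H$ by adding a disjoint copy of every rim and joining the copy of each rim vertex $x$ to all of $Y(x)$. Then $H^+$ excludes a clique minor of constant size.

*Proof.* Discard empty vortices. Add the boundary arcs of the discs $\Delta_i$ to $G_0$ as edges, temporarily allowing loops and parallel edges. Add $O(n)$ further edges outside the discs to make the embedding cellular. Apply barycentric subdivision twice to the complement of the open discs. Finally, triangulate each disc from one new central vertex. The result is $P$.

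The $i$-th rim is the boundary cycle of $\Delta_i$, starting at $x_1$, with its last edge omitted. Put $Y(x_j)=Y_j$. For a new rim vertex $z$ whose nearest preceding original vertex is $x_j$, put $Y(z)=Y_j\cup\{z\}$. Let $H$ be the union of $P$ and the vortices, with each vertex outside $P$ joined to every rim vertex whose bag contains it.

The bags along each rim still form a path decomposition. Now add to each $Y(x)$ the copies of $x$ and of its successor on the rim. This shows that $H^+$ minus the $p$ central vertices is $O(1)$-nearly embedded. Property 5 follows from (F2).

When an arc is subdivided, put its length on one piece and zero on the others. Give every remaining direction of every edge a length $\Lambda$ larger than the sum of all original lengths. Finite distances between original vertices are unchanged, and infinite ones become at least $\Lambda$. ∎

Both reductions can be carried out so that symmetric lengths stay symmetric. From now on we work in $H$.

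Break ties by giving the $j$-th edge a secondary length $2^j$ and comparing lexicographically. The shortest path $\pi(u,v)$ is then unique, and its subpaths are the shortest paths between their ends. Secondary lengths are used only during preprocessing.

## 3. Two hierarchies

We need one hierarchy on the edges of $H$ and another on the set $F$ of faces of $P$. In either case, call the elements *cells*. For a set $R$ of cells, let $\partial R$ be the set of vertices incident both to a cell in $R$ and to a cell outside $R$.

For $A\subseteq F$, let $\operatorname{bd}(A)$ be the set of edges of $P$ with exactly one incident face in $A$. Every vertex has even degree in $\operatorname{bd}(A)$.

- An *edge region* is any nonempty set $R$ of edges of $H$. Put $\beta(R)=|\partial R|$.
- A *face region* is a nonempty set $R\subseteq F$ that is connected in the dual of $P$. Put $\beta(R)=|\operatorname{bd}(R)|\ge|\partial R|$.

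The next two lemmas give a variant of recursive $r$-divisions [12] in which face regions stay connected.

**Lemma 5.** Every region $R$ can be partitioned into at most five regions $R'$ with $\sum\beta(R')\le\beta(R)+O(\sqrt{|R|})$. We may additionally require either one of the following:

- (a) each part is a single cell or has at most $\frac34|R|$ cells;
- (b) each part has $\beta(R')\le\frac34\beta(R)+O(\sqrt{|R|})$.

*Proof.* The *interface* of a partition is the set of vertices shared by different parts (for edge regions), or the set of edges between different parts (for face regions). We prove the following.

> **Claim.** For any nonnegative weights on the cells of $R$ with total 1, there is a partition into at most five regions, each a single cell or of weight at most $3/4$, with interface size $O(\sqrt{|R|})$.

To deduce the lemma, charge each element counted by $\beta(R)$ to an incident cell of $R$. Each cell receives charge at most 3, and $\beta(R')$ is at most the charge of $R'$ plus the interface size. Uniform weights give (a). Weights proportional to the charges give (b), which is trivial if $\beta(R)=0$.

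*Edge regions.* Subdivide each edge of $R$, put its weight on the subdividing vertex, and apply (F4). Group the edges by the component containing their subdividing vertex. An edge whose subdividing vertex is in the separator forms its own group. The interface has size $O(\sqrt{|R|})$. While two groups both have weight at most $1/3$, merge them. At most three groups remain.

*Face regions.* Let $D$ be the dual graph restricted to $R$. It is connected and has maximum degree at most 3. For $U\subseteq R$, let $\delta(U)$ be the number of edges of $D$ leaving $U$. Let $1\le\sigma=O(\sqrt{|R|})$ bound the separator size in (F4) for all subgraphs of $D$, and put $\tau=9\sigma+9$.

Call $U$ *big* if its weight exceeds $3/4$, $D[U]$ is connected, and $D-U$ is connected or empty. Choose $U$ inclusion-minimal among big sets with $\delta(U)\le\tau$. Such a set exists because $R$ qualifies.

*Case 1: $\delta(U)\le\tau-3$.* Pick $x\in U$ with a neighbour outside $U$, or any $x$ if $U=R$. The graph $D[U]-x$ has at most three components. Each has connected complement and at most $\tau$ leaving edges, so by minimality each has weight at most $3/4$. These components, $\{x\}$, and $R\setminus U$ (if nonempty) form the required partition.

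*Case 2: $\delta(U)>\tau-3$.* Apply (F4) to $D[U]$, weighting each node by its number of edges leaving $U$. Call the individual separator nodes and the remaining components *blocks*. At most $3\sigma$ edges join different blocks. Every block $B$ satisfies
$$\delta(B)\le 2\tau/3+3\sigma=\tau-3.$$

Let $U'\subseteq U$ be an inclusion-minimal big union of blocks. If only one block of $U'$ had neighbours outside $U'$, then $\delta(U')\le\tau-3<\delta(U)$, contradicting the minimality of $U$. So at least two blocks do. Split $U'$ into two connected unions of blocks, one containing each of these two blocks. Both have connected complement, so by minimality of $U'$ both have weight at most $3/4$. Together with $R\setminus U'$ they form a partition with interface size at most $\tau+3\sigma$.

Each appeal to minimality either succeeds or exhibits a smaller set, so the argument gives a polynomial-time algorithm. ∎

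**Lemma 6.** For either kind of cell and every $m\ge1$, there are nested partitions of the cells into regions at levels $0,\dots,m$ such that:

- level 0 has one region, and level $m$ consists of single cells;
- each region has at most $b=O(n^{c_0/m})$ children, where $c_0$ is a constant;
- at each level, $\sum_R|\partial R|^2=O(n)$.

*Proof.* In one round, split every region using (a), and then split every resulting part using (b). A region $R$ yields at most 25 parts. For suitable constants $c,c'$, they satisfy
$$\sum\beta(R')^2\le\Bigl(\tfrac34\beta(R)+c\sqrt{|R|}\Bigr)\Bigl(\beta(R)+c\sqrt{|R|}\Bigr)\le\tfrac78\beta(R)^2+c'|R|.$$
Let $s_i$ be the sum of $\beta(R)^2$ after $i$ rounds. Then $s_0=0$ and $s_{i+1}\le\frac78s_i+O(n)$, so $s_i=O(n)$ for all $i$.

After $L=O(\log n)$ rounds all regions are single cells. Run $m\lceil L/m\rceil$ rounds and keep every $\lceil L/m\rceil$-th partition. ∎

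## 4. Side tests by table lookup

A *geodesic* is a path $\pi(x,y)$ that lies in $P$ and has no internal vertex on a rim. An *elementary path* is a geodesic, a subpath of a rim, or a single edge of $P$. We ignore orientations. Subpaths of elementary paths are elementary, and at most four elementary paths have any given pair of ends.

Call $A\subseteq F$ *simple* if $\operatorname{bd}(A)$ is the sum modulo 2 of at most $(g+1)(4p+4)$ elementary paths.

**Lemma 7.** There is a shared structure of size $O(mbn)$ relative to which every simple set $A$ has a representation of size $O(mb)$ that decides "$f\in A$?" in $O(m)$ time.

*Proof.* Use the face hierarchy. Choose a reference face $o(R)$ in each region $R$, and put $o=o(F)$. An edge is *inner* to $R$ if both its faces lie in $R$. For each child $R'$ of $R$, choose a dual path inside $R$ from $o(R)$ to $o(R')$, and let $\gamma(R')$ be the set of edges it crosses. These edges are inner to $R$.

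Each face $f$ stores its chain of regions $F=R_0\supseteq\dots\supseteq R_m=\{f\}$, as child indices. For an edge set $Z$, define
$$\langle Z,f\rangle=\sum_{i=1}^m|Z\cap\gamma(R_i)|\pmod 2.$$
The chosen dual paths concatenate to a walk from $o$ to $f$. Thus $\langle\operatorname{bd}(A),f\rangle=1$ exactly when one of $o,f$ is in $A$ and the other is not. We store whether $o\in A$. By linearity, it remains to represent one elementary path $Q$ so that $\langle Q,f\rangle$ can be evaluated.

Let $Q|_R$ be the minimal subpath of $Q$ containing all edges of $Q$ inner to $R$. It may be empty. We need two observations.

1. If $R'$ is a child of $R$, then $(Q|_R)|_{R'}=Q|_{R'}$ and $Q\cap\gamma(R')=Q|_R\cap\gamma(R')$.
2. Each end of $Q|_R$ is an end of $Q$ or lies in $\partial R$. Indeed, if $Q$ continues beyond that end, its next edge has a face outside $R$.

For a nonempty elementary path $Q=Q|_R$, the *record* of $(R,Q)$ is an array indexed by the children $R'$ of $R$. The entry for $R'$ holds the parity of $|Q\cap\gamma(R')|$ and a pointer to the record of $(R',Q|_{R'})$. The pointer is null if $Q|_{R'}$ is empty. By observation 1, we obtain $\langle Q,f\rangle$ by starting at $(F,Q)$, following the chain of $f$, and adding the stored bits. This takes $O(m)$ time.

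The shared structure holds every record $(R,Q)$ in which both ends of $Q$ lie in $\partial R$. Its size is $O(b\sum_R|\partial R|^2)=O(mbn)$. Shared records point only to shared records. This follows from observation 2, because a vertex of $\partial R$ incident to a face of $R'$ lies in $\partial R'$.

Now let $Q$ be any elementary path. By observation 2, the record of $(R,Q|_R)$ is shared unless some end of $Q$ has all its incident faces in $R$. This happens for at most two regions per level. So $Q$ needs only $O(m)$ additional records, each of size $O(b)$. ∎

## 5. Finding a constant number of candidates

The next lemma plays the role of the centroid search in [15, 20]. It uses a tree–cotree decomposition [11].

**Lemma 8.** Let $T$ be a spanning tree of $P$ in which every path is a concatenation of at most $4p+3$ elementary paths, and let $M\subseteq E(T)$. There is a binary decision tree on faces, with $O(|M|+1)$ nodes and depth $O(\log n)$, such that:

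- every internal node tests membership in a simple set;
- the vertices of the faces reaching any one leaf lie in at most three components of $T-M$.

*Proof.* The duals of the edges outside $T$ connect all faces. Otherwise $T$ would contain a nonempty set $\operatorname{bd}(A)$, which is impossible because that set has even degrees. Choose a dual spanning tree $C$ among these edges. By Euler's formula, exactly $g$ edges belong to neither $T$ nor $C$.

For $e\in C$, let $A_e$ be the face set of one component of $C-e$. The even subgraph $\operatorname{bd}(A_e)$ contains no edge of $C$ other than $e$, so it has at most $g+1$ edges outside $T$. It is the sum of the fundamental cycles of those edges with respect to $T$. Each such cycle consists of at most $4p+4$ elementary paths. Hence $A_e$ is simple.

A *side* is a pair consisting of a face and one of its edges. For a subtree $X$ of $C$, call a side of a face of $X$ *exposed* if its edge is not an edge of $X$. The exposed sides form a closed walk that visits every vertex of every face of $X$. This follows by induction, since attaching a triangle replaces one side of the walk by two.

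Call an exposed side *bad* if its edge is not in $T-M$, and let $\nu(X)$ count the bad sides. The walk can change components of $T-M$ only at a bad side. It therefore meets at most $\max(1,\nu(X))$ components. Initially, $\nu(C)=2|M|+2g$.

We build the decision tree recursively, starting with $X=C$. If $\nu=\nu(X)\le3$, make a leaf. Otherwise attach to each face of $X$ one pendant node per bad side. The resulting tree has maximum degree at most 3.

Some edge $e$ of this tree has at least $\nu/3$ pendant nodes on each side. If not, orient every edge towards the side with more than $2\nu/3$ pendant nodes, and consider a sink. The sink cannot be a pendant node. If it is a face, its at most three branches hold fewer than $\nu$ pendant nodes in total, a contradiction.

Since $\nu\ge4$, each side of $e$ has at least two pendant nodes, so $e$ is an edge of $X$. Test membership in $A_e$ and recurse on the two components of $X-e$. Their values $\nu_1,\nu_2$ satisfy
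$$(\nu_1-2)+(\nu_2-2)=\nu-2,\qquad 0\le\nu_i-3\le\tfrac23(\nu-3).$$
So the decision tree has at most $\max(1,\nu(C)-2)$ leaves and depth $O(\log n)$. ∎

Fix a source $u\in V(H)$ and a set $S\subseteq V(H)$. The *label* of a vertex $v$ is the first vertex of $S$ on $\pi(u,v)$, or $\bot$ if there is none.

Independently of $u$ and $S$, give each vertex $v$ an *anchor*. This is $v$ itself if $v\in V(P)$, and otherwise a rim vertex whose bag contains $v$. Fix a face $f(v)$ incident to the anchor.

**Lemma 9.** For all $u$ and $S$ there is a binary decision tree with $O(|S|+1)$ nodes and depth $O(\log n)$, whose tests are simple sets and whose leaves hold lists of $O(1)$ labels. For every $v\in V(H)$, the list reached by $f(v)$ contains the label of $v$.

*Proof.* Let $T_u$ be the shortest-path tree from $u$ in $H$. The label classes partition $T_u$ into $K\le|S|+1$ subtrees. In particular, each class is connected in $H$, and at most $|S|$ edges of $T_u$ join different classes.

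*Step 1: cut the rims into intervals.* By Lemma 4 and (F3), there is a constant integer $\eta\ge1$ such that every simple minor of $H^+$ on $r$ vertices has at most $\eta r$ edges.

Say that an interval of a rim *sees* a label if one of its bags contains a vertex with that label. Scan each rim, closing the current interval as soon as it sees at least $2\eta$ labels. Since bags have constant size, every interval sees $O(1)$ labels. At most one interval per rim is left unclosed.

Suppose $t$ intervals are closed. In $H^+$, contract each label class and the copy of each closed interval. These sets are connected and pairwise disjoint. We obtain a simple minor with $t+K$ vertices and at least $2\eta t$ edges. Thus $2\eta t\le\eta(t+K)$, so $t\le K$. There are at most $K+p$ intervals in all.

*Step 2: build a spanning tree of $P$.* Let $T'$ consist of the rims together with the $T_u$-parent edge of every vertex of $P$ that is neither $u$ nor on a rim. These edges lie in $P$ by property 3 of Lemma 4.

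Then $T'$ is a spanning forest of $P$. Its components are the rims, with subtrees of $T_u$ hanging from their vertices, and possibly one subtree of $T_u$ rooted at $u$. Every path in $T'$ consists of at most two geodesics and one rim subpath. Add at most $p$ edges of $P$ to obtain a spanning tree $T$. Every path in $T$ consists of at most $3(p+1)+p$ elementary paths.

*Step 3: apply Lemma 8.* Let $M$ consist of:

- the edges added in Step 2;
- the rim edges between consecutive intervals;
- the parent edges in $T'$ whose ends have different labels.

Then $|M|=O(|S|+1)$. Each component of $T-M$ is of one of two kinds. It may contain no rim vertex and have a single label, which we assign to it. Or it is one interval with single-label trees hanging from its vertices, and we assign to it all labels seen by that interval.

Each component receives $O(1)$ labels. The label of any vertex $v$ is assigned to the component containing its anchor. Apply Lemma 8, and at each leaf list the labels assigned to its at most three components. ∎

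Call this decision tree the *forward locator* of $(u,S)$. Reversing all arcs does not change the elementary paths. So there is also a *backward locator* of $(u,S)$, which on input $v$ returns $O(1)$ candidates for the last vertex of $S$ on $\pi(v,u)$.

## 6. The oracle: proof of Theorem 1

Use the edge hierarchy. For a vertex $x$, let $R(x)$ be the deepest region containing all edges at $x$, and let $\ell(x)$ be its level. Since $x$ has degree at least 2, we have $\ell(x)<m$.

For a region $R$ of level less than $m$, let $N(R)$ be the union of $\partial R'$ over its children $R'$. The definitions give
$$x\in N(R(x)),\qquad \partial R\subseteq N(R),\qquad \ell(s)<\ell(x)\ \text{ for all }s\in\partial R(x).$$

**Stored data.** We store:

- for each region $R$ of level less than $m$, a table of $d_H(x,y)$ for all $x,y\in N(R)$;
- for each vertex $x$, the face $f(x)$, the region $R(x)$, and the index of $x$ in $N(R(x))$;
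- for each vertex $x$, the forward and backward locators of $(x,\partial R(x))$, with their tests represented by Lemma 7.

A candidate $s$ is stored with $d_H(x,s)$ in the forward locator and with $d_H(s,x)$ in the backward locator.

**Space.** By Cauchy–Schwarz, $|N(R)|^2\le b\sum_{R'}|\partial R'|^2$, summing over the children of $R$. By Lemma 6, the tables therefore take $O(mbn)$ space. The total number of locator nodes is of order
$$\sum_x\bigl(|\partial R(x)|+1\bigr)\le\sum_R|N(R)|\bigl(|N(R)|+1\bigr)=O(mbn).\tag{1}$$
Each node takes $O(mb)$ space, so the total is $O(m^2b^2n)$.

**Query $(u,v)$.**

1. Generate *forward states*, starting from $(u,0)$. From a state $(x,a)$, run the forward locator of $x$ on $v$. For each candidate $s\ne\bot$, generate $(s,\ a+d_H(x,s))$.
2. Generate *backward states*, starting from $(v,0)$. From a state $(y,a')$, run the backward locator of $y$ on $u$. For each candidate $s\ne\bot$, generate $(s,\ a'+d_H(s,y))$.
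3. Return the minimum of $a+d_H(x,y)+a'$ over all forward states $(x,a)$ and backward states $(y,a')$ with $R(x)=R(y)$. The middle term is read from the table.

**Time.** Every state generates $O(1)$ states of strictly smaller level. Hence there are $2^{O(m)}$ states and $2^{O(m)}$ pairs of states. A locator call takes $O(m\log n)$ time. The total is $2^{O(m)}\log n$.

**Correctness.** Every value considered is the length of a walk from $u$ to $v$. It remains to show that one of them equals $d_H(u,v)$.

Let $t$ be the minimum level of a vertex on $\pi(u,v)$. Let $x^*$ and $y^*$ be the first and last vertices of level $t$ on this path. Every vertex of the path has all its edges in one level-$t$ region. Consecutive vertices share an edge, so this region is the same for all of them. Thus $R(x^*)=R(y^*)$.

Suppose that $(x,d_H(u,x))$ is a forward state and that $x$ strictly precedes $x^*$ on the path. Then $\ell(x)>t$, so not all edges at $x^*$ lie in $R(x)$. Let $s$ be the first vertex of $\pi(x,v)$ with an incident edge outside $R(x)$. It comes after $x$ and no later than $x^*$.

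The path enters $s$ by an edge of $R(x)$, so $s$ is the first vertex of $\partial R(x)$ on $\pi(x,v)$. By Lemma 9, $s$ is a candidate. Therefore $(s,d_H(u,s))$ is a forward state.

By induction, $(x^*,d_H(u,x^*))$ is a forward state. Symmetrically, $(y^*,d_H(y^*,v))$ is a backward state. Step 3 considers this pair and obtains $d_H(u,v)$.

Finally, $b^2=O(n^{2c_0/m})$. Replacing $m$ by $\lceil2c_0\rceil m$ and applying Lemmas 3 and 4 proves Theorem 1. ∎

## 7. Constant query time: proof of Theorem 2

For constant $m$, the only non-constant part of a query is the descent through the locators. In undirected graphs we can replace this descent by a lookup.

The *atoms* of a collection of sets are the nonempty classes of elements with the same membership pattern. We use one further published result. It was applied to distance problems in minor-free graphs by Ducoffe, Habib and Viennot [10].

**(F5) Chazelle–Welzl** [6]. Let $\mathcal A$ be a family of subsets of a $q$-element set such that any $r$ members have $O(r^2)$ atoms. Then the elements can be ordered so that every member of $\mathcal A$ is a union of $O(\sqrt q\log q)$ intervals. The order is computable in time polynomial in $q$ and $|\mathcal A|$.

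**Lemma 10.** If all lengths are symmetric, any $r$ simple sets have $O(r^2)$ atoms.

*Proof.* By symmetry and uniqueness, two geodesics that share vertices $x$ and $y$ share the whole subpath between them. Their intersection is therefore empty or a path.

Let $Z$ be the union of all rims and the $O(r)$ elementary paths describing the given sets. Build $Z$ by starting with the rims and adding these paths one at a time. A rim subpath adds nothing. A single edge raises the dimension of the cycle space by at most one. A geodesic meets the rims only at its ends, so it meets the current union in $O(r)$ subpaths and raises the dimension by $O(r)$. Hence the cycle space of $Z$ has dimension $O(r^2)$.

The map $A\mapsto\operatorname{bd}(A)$ is linear over $\mathbb F_2$ and sends unions of atoms into this cycle space. Its kernel is $\{\emptyset,F\}$, because the dual graph is connected. So there are $O(r^2)$ atoms. ∎

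Apply (F5) to the family of all tests in all locators, and store the position of each face in the resulting order. In a locator with $K$ nodes, the leaf reached by a face is a piecewise constant function of its position, with $O(K\sqrt n\log n)$ pieces.

Store this function in a trie on positions, of depth $m$ and arity $\lceil|F|^{1/m}\rceil$. Expand a trie node only if the function is not constant on its range. Each breakpoint causes at most $m$ expansions. The trie therefore takes $O(Kmn^{1/2+1/m}\log n)$ space and evaluates the locator in $O(m)$ time.

By (1), the whole oracle now takes $O(m^2bn^{3/2+1/m}\log n)$ space and has query time $2^{O(m)}$. Choosing a sufficiently large constant $m=O(1/\varepsilon)$ proves Theorem 2. ∎

## 8. Remarks

The reduction in Lemma 3 is the standard separator technique for distance queries (see, e.g., [2, 9]). The linked records in Lemma 7 resemble path unpacking in multilevel route planning [8].

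Lemma 10 uses symmetry, because two directed shortest paths can meet many times. So Theorem 2 does not settle the question of [19] on constant query time in digraphs. It also remains open whether the oracles of Theorem 1 can be built in almost-linear time.

## References

1. N. Alon, P. Seymour, R. Thomas. A separator theorem for nonplanar graphs. *J. AMS*, 1990.
2. S. Arikati, D. Chen, L. P. Chew, G. Das, M. Smid, C. Zaroliagis. Planar spanners and approximate shortest path queries among obstacles in the plane. ESA 1996.
3. S. Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. *ACM Trans. Algorithms*, 2019.
4. P. Charalampopoulos, P. Gawrychowski, Y. Long, S. Mozes, S. Pettie, O. Weimann, C. Wulff-Nilsen. Almost optimal exact distance oracles for planar graphs. *J. ACM* 70(2), 2023.
5. P. Charalampopoulos, P. Gawrychowski, S. Mozes, O. Weimann. Almost optimal distance oracles for planar graphs. STOC 2019.
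6. B. Chazelle, E. Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. *Discrete Comput. Geom.*, 1989.
7. E. Demaine, M. Hajiaghayi, K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. FOCS 2005.
8. D. Delling, A. Goldberg, T. Pajor, R. Werneck. Customizable route planning. SEA 2011.
9. H. Djidjev. Efficient algorithms for shortest path queries in planar digraphs. WG 1996.
10. G. Ducoffe, M. Habib, L. Viennot. Diameter, eccentricities and distance oracle computations on H-minor free graphs and graphs of bounded (distance) Vapnik–Chervonenkis dimension. *SIAM J. Comput.*, 2022.
11. D. Eppstein. Dynamic generators of topologically embedded graphs. SODA 2003.
12. G. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. *SIAM J. Comput.*, 1987.
13. V. Fredslund-Hansen, S. Mozes, O. Weimann. A tight bound for facial distance patterns in planar graphs. arXiv:2608.07187, 2026.
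14. V. Fredslund-Hansen, S. Mozes, C. Wulff-Nilsen. Truly subquadratic exact distance oracles with constant query time for planar graphs. ISAAC 2021.
15. P. Gawrychowski, S. Mozes, O. Weimann, C. Wulff-Nilsen. Better tradeoffs for exact distance oracles in planar graphs. SODA 2018.
16. D. Harel, R. Tarjan. Fast algorithms for finding nearest common ancestors. *SIAM J. Comput.*, 1984.
17. G. Joret, D. Wood. Complete graph minors and the graph minor structure theorem. *J. Combin. Theory B*, 2013. arXiv:1105.3549.
18. A. Karczmarz, D. W. Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. SODA 2025. arXiv:2410.12003.
19. H. Le, C. Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. SODA 2024. arXiv:2304.01790.
20. Y. Long, S. Pettie. Planar distance oracles with better time-space tradeoffs. SODA 2021. arXiv:2007.08585.
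21. W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.*, 1967.
22. S. Mozes, D. Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313, 2026.
23. N. Robertson, P. Seymour. Graph minors XVI: Excluding a non-planar graph. *J. Combin. Theory B*, 2003.
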